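# Two-sided high-dimensional expanders of polynomial degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaufman and Oppenheim gave an elementary construction of bounded-degree one-sided local spectral expanders. The known route to *two-sided* $\lambda$-expansion in bounded degree is to take a skeleton of a complex of dimension at least $1/\lambda$, which gives degree exponential in $1/\lambda$. For every $n\ge2$ and $0<\lambda<1$ we construct an explicit infinite family of $n$-dimensional two-sided $\lambda$-local spectral expanders of degree at most $(6/\lambda)^{c_n}$. This is optimal up to the value of the exponent $c_n$. The complexes are clique complexes, and their automorphism groups are transitive on ordered simplices.

## 1. Introduction

Let $X$ be a finite pure $n$-dimensional simplicial complex. Its *degree* $\Delta(X)$ is the largest number of $n$-faces containing one vertex.

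Let $\sigma$ be a face with $|\sigma|\le n-1$, possibly empty. Choose a uniformly random $n$-face containing $\sigma$, and then a uniformly random ordered pair $(x,y)$ of distinct vertices of that face outside $\sigma$. The *link walk* of $\sigma$ is the operator
$$M_\sigma f(x)=\mathbb E[f(y)\mid x].$$
This is the weighted walk used in [KO], and it is self-adjoint with respect to the law of $x$. Its *nontrivial eigenvalues* are its eigenvalues on functions of mean zero.

We call $X$ a *one-sided $\lambda$-expander* if all nontrivial eigenvalues of all link walks are at most $\lambda$. We call it a *two-sided $\lambda$-expander* if they all lie in $[-\lambda,\lambda]$. In either case, if $\lambda<1$ then all these links are connected. This is equivalent to $X$ being *strongly gallery connected* [KO, Remark 2.1].

### 1.1 Previous results

**One-sided expansion.** The main theorem of Kaufman and Oppenheim [KO, Theorem 1.2] gives, for $n\ge2$ and a prime power $q>(n-1)^2$, an infinite bounded-degree family of one-sided $\frac1{\sqrt q-(n-1)}$-expanders. They are $(n+1)$-partite clique complexes without free faces. They admit a group of automorphisms that is transitive on $n$-faces and induces the dihedral group on the $n+1$ types.

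Earlier examples came from Ramanujan complexes [LSV]. The construction of [KO] was simplified in [HS], and extended to Chevalley groups in [OP] and to Kac–Moody–Steinberg groups in [GV]. In all these complexes the one-dimensional links are bipartite, so none of them is a two-sided $\lambda$-expander for any $\lambda<1$.

**Two-sided expansion.** Dinur and Kaufman [DK] obtained bounded-degree two-sided expanders as weighted $n$-skeleta of Ramanujan complexes of a much larger dimension $N$. The same method applies to coset complexes.

In such a skeleton, the link of a face with $n-1$ vertices is $(N-n+2)$-partite. By Hoffman's bound it has an eigenvalue at most $-1/(N-n+1)$, which forces $N\ge1/\lambda$. A vertex of an $N$-dimensional Ramanujan or Kaufman–Oppenheim complex has $2^{\Omega(N^2)}$ neighbours. So these two-sided expanders have degree
$$2^{\Omega(1/\lambda^2)},$$
already for $n=2$. Covers [Dik] and local lifts [BDM] produce further families from existing ones. For instance, the regular two-dimensional two-sided expanders of [BDM] have $\exp(\mathrm{poly}(1/\lambda))$ triangles on each edge.

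To my knowledge, $\exp(\mathrm{poly}(1/\lambda))$ was the best known degree bound in every dimension $n\ge2$. Product constructions [Gw] do not reach arbitrarily small $\lambda$. The recent constructions [HR, Mao] have unbounded degree. The recent advances [DOV, OAI] concern coboundary expansion, a different notion.

**Symmetry.** Answering a question of Dinur, Friedgut and Iluz [FI] constructed *hyper-regular* one-sided expanders, in which the size of a link depends only on the dimension of the face. Their general construction is a partite product of $(n+1)!$ permuted copies of a Kaufman–Oppenheim complex. This raises the degree to the power $(n+1)!$.

### 1.2 New results

**Theorem 1.** Let $n\ge2$ and let $q\ge17$ be an odd prime power. There is an explicit sequence of finite complexes $X_s$, $s\ge 2n+4$, with the following properties.

1. $X_s$ is a pure $n$-dimensional, strongly gallery connected clique complex with no free faces.
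2. The number of vertices of $X_s$ tends to infinity with $s$.
3. Every vertex lies in exactly $Q$ faces of dimension $n$, where $Q$ does not depend on $s$ and $Q\le q^{4^{n+2}}$.
4. $X_s$ is a **two-sided** $\frac{2}{\sqrt q-2}$-expander.
5. For every $k\le n$, the group $\operatorname{Aut}(X_s)$ is transitive on **ordered** $k$-faces.

Here "explicit" means that, for fixed $n$ and $q$, the complex can be built in time polynomial in its size. By item 5, $X_s$ is hyper-regular and every link walk is the simple random walk on a regular graph. I know of no earlier bounded-degree families of two-sided expanding clique complexes with arbitrarily small $\lambda$; a proper skeleton is never a clique complex.

Let $\Delta_n(\lambda)$ be the least $\Delta$ for which there are arbitrarily large $n$-dimensional two-sided $\lambda$-expanders of degree at most $\Delta$.

**Corollary 2.** For all $n\ge2$ and $0<\lambda<1$,
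$$\frac{1}{n!}\Big(\frac1\lambda\Big)^{n-1}\ \le\ \Delta_n(\lambda)\ \le\ \Big(\frac6\lambda\Big)^{2^{2n+5}} .$$
In particular, $\log\Delta_n(\lambda)=\Theta_n(\log(1/\lambda))$ as $\lambda\to0$.

The lower bound is a standard observation; compare [DH, Proposition 9.6]. The upper bound is new, and reduces the dependence on $1/\lambda$ from exponential to polynomial.

Theorem 1 keeps all the qualitative conclusions of [KO, Theorem 1.2] except partiteness, which is incompatible with two-sided expansion. There is also a partite version.

**Theorem 3.** Let $n\ge 2$ and let $q\ge17$ be any prime power. There is an explicit sequence of $(n+1)$-partite one-sided $\frac2{\sqrt q-2}$-expanders satisfying items 1, 2, 3 and 5 of Theorem 1, with $Q\le q^{4^{n+1}}$.

This replaces the dihedral group of [KO] by the full symmetric group. It also replaces the factorial exponent of [FI] by an exponential one.

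Our degree bounds are doubly exponential in $n$. The gain over skeleta occurs when $\lambda$ is exponentially small in $n$, in particular for fixed $n$ and $\lambda\to0$. For fixed $\lambda$ and $n\to\infty$, skeleta remain sparser.

### 1.3 The idea

The complexes of [KO] have $n+1$ vertex types, and this causes their large negative eigenvalues. We allow many more types while keeping the vertex stabilizers of size polynomial in $q$.

To each subspace $W$ of $V=\mathbb F_q^d$ we attach a group $K_W$, compatibly with all linear maps of $V$. The group $K_V$ is arbitrarily large. For $W\ne V$ the group $K_W$ has bounded size, because $\Lambda^dW=0$. Every hyperplane of $V$ can then serve as a vertex type, and the types can themselves be arranged into a two-sided expander.

Several ingredients come from earlier work. The coset framework and the cyclic arrangement of generators are from [KO]. Angles between fixed subspaces were introduced in this context in [DJ, EJ]. Large algebras in which all subalgebras with fewer generators are small go back to Golod [Gd]. Decomposing a representation over an abelian subgroup, as in Proposition 7, is a standard device in proofs of property (T); see [Sh]. Proposition 8 is a form of Oppenheim's descent argument [Opp]. The complex of types in Section 5 is a version of the clique-free graphs of Bishnoi, Ihringer and Pepe [BIP].

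## 2. The groups

Fix a prime power $q$ and integers $d\ge3$ and $s\ge2d$. Put $V=\mathbb F_q^d$, and fix a nontrivial additive character $\psi$ of $\mathbb F_q$.

Partition $\mathbb Z$ into *blocks* $\{kd,\dots,kd+d-1\}$, $k\in\mathbb Z$. For $p\in\mathbb Z/2d\mathbb Z$ and $1\le\ell\le s$, place the $\ell$ factors of $V^{\otimes \ell}$ at the consecutive integers $p,\dots,p+\ell-1$. Let $A_{p,\ell}$ be the quotient of $V^{\otimes\ell}$ by the span of the pure tensors that have two equal factors in the same block. This does not depend on the representative of $p$. If the interval meets successive blocks in $\ell_1,\dots,\ell_r$ points, then
$$A_{p,\ell}=\Lambda^{\ell_1}V\otimes\cdots\otimes\Lambda^{\ell_r}V. \tag{1}$$

Write $[v_1,\dots,v_\ell]_p$ for the image of $v_1\otimes\dots\otimes v_\ell$. We call it a *word* of length $\ell$ with letters $v_i$. It *starts* at $p$ and *ends* at $p+\ell$, both taken modulo $2d$. A scalar multiple of a word is a word.

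Let $A=\bigoplus_{p,\ell}A_{p,\ell}$. The product of two words is their concatenation if the second starts where the first ends and the total length is at most $s$. Otherwise the product is zero. Concatenation respects the defining relations, so $A$ is a finite nilpotent associative algebra, graded by length.

Hence $1+A$ is a finite group, and $1+B$ is a subgroup for every subalgebra $B$. For $x,y\in A$ we have
$$(1+x)(1+y)(1+x)^{-1}(1+y)^{-1}=1+(xy-yx)(1+x)^{-1}(1+y)^{-1}. \tag{2}$$

For a subspace $W\le V$, a *$W$-word* is a word with all its letters in $W$. Let $A_W$ be the span of the $W$-words, and let $A_W^{\ge\ell}$ be the span of those of length at least $\ell$. Define
$$K_W=\big\langle\, 1+[w]_p:\ w\in W,\ p\in\mathbb Z/2d\mathbb Z\,\big\rangle,\qquad G=K_V .$$
Since $(1+[u]_p)(1+[w]_p)=1+[u+w]_p$, we have
$$\langle K_U,K_W\rangle=K_{U+W}. \tag{3}$$

**Lemma 4.** Let $W$ be a proper subspace of $V$.

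(a) Every $W$-word of length at least $2d-1$ is zero.

(b) For every $\ell\ge1$, the group $1+A_W^{\ge \ell}$ is generated by the elements $1+x$, where $x$ is a $W$-word of length at least $\ell$. Moreover, $K_W=1+A_W$.

(c) The order of $K_W$ depends only on $q$, $d$ and $\dim W$. It is at most $q^{D(d)}$, where $D(d)=2^{2d-1}+d\,2^d\le 4^d$.

*Proof.* (a) Any $2d-1$ consecutive integers contain a whole block, and $\Lambda^dW=0$.

(b) The quotient $(1+A_W^{\ge \ell})/(1+A_W^{\ge \ell+1})$ is the additive group of the length-$\ell$ part of $A_W$. This group is generated by the $W$-words of length $\ell$. The first claim follows by downward induction on $\ell$.

Clearly $K_W\le 1+A_W$. For the converse, we show by induction on length that $1+z\in K_W$ for every nonzero $W$-word $z$. Length one is the definition. Otherwise write $z=xy$ with $x,y$ shorter $W$-words. By (a), none of the lengths of $x,y,z$ is divisible by $2d$. Hence $x^2=y^2=yx=0$, and (2) shows that $1+z$ is the commutator of $1+x$ and $1+y$.

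(c) The space $A_W\cap A_{p,\ell}$ is given by (1) with $W$ in place of $V$. Together with (a), (b) and $s\ge 2d$, this proves the first claim.

For the bound, note that $\sum_j\dim\Lambda^jW\le2^{d-1}$. Intervals inside one block therefore contribute at most $2d\cdot2^{d-1}$ to $\dim A_W$. An interval meeting exactly two blocks is determined by $(\ell_1,\ell_2)$ and by the block boundary it crosses. There are two boundaries modulo $2d$, so these intervals contribute at most $2(2^{d-1})^2$. Intervals meeting three or more blocks contain a whole block and contribute nothing. ∎

**Lemma 5.** $|G|\ge2^{s/2}$.

*Proof.* Let $(e_i)_{i\in\mathbb Z/d\mathbb Z}$ be a basis of $V$, and put $w(p,\ell)=[e_p,\dots,e_{p+\ell-1}]_p$. By (1), this word is nonzero for all $\ell\le s$.

We claim that for every odd $\ell\le s$ there is $g_\ell\in G$ with
$$g_\ell\equiv1+w(0,\ell)\pmod{A_V^{\ge\ell+1}}.$$
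For $\ell=1$, take a generator. Suppose $g_\ell$ is given and $\ell+2\le s$. As $d\geq3$, Lemma 4(b) gives $1+w(\ell,2)\in G$. We have $w(0,\ell)w(\ell,2)=w(0,\ell+2)$. We also have $w(\ell,2)w(0,\ell)=0$, because the odd number $\ell+2$ is not divisible by $2d$. By (2), the commutator of $g_\ell$ and $1+w(\ell,2)$ serves as $g_{\ell+2}$.

So the chain of subgroups $G\cap(1+A_V^{\ge\ell})$, $1\le\ell\le s+1$, has at least $s/2$ strict inclusions. ∎

Every linear map $\varphi:V\to V$, invertible or not, acts on words letter by letter. This defines an algebra endomorphism of $A$, and hence a group endomorphism $\varphi_*$ of $G$. We have $(\varphi\varphi')_*=\varphi_*\varphi'_*$ and $\varphi_*(K_W)=K_{\varphi(W)}$. If $\varphi$ is the identity on $W$, then $\varphi_*$ is the identity on $K_W$.

Call hyperplanes $H_1,\dots,H_k$ of $V$ *independent* if their intersection has codimension $k$.

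**Lemma 6.** (a) $K_U\cap K_W=K_{U\cap W}$ for all subspaces $U,W$.

(b) Let $H_1,\dots,H_k$ be independent hyperplanes. If the cosets $g_1K_{H_1},\dots,g_kK_{H_k}$ in $G$ intersect pairwise, then they have a common element.

*Proof.* (a) Choose a projection $\varphi$ of $V$ onto $U$ with $\varphi(W)=U\cap W$. If $g\in K_U\cap K_W$, then $g=\varphi_*(g)\in K_{U\cap W}$. The other inclusion is clear.

(b) We use induction on $k$; the cases $k\le2$ are trivial. By induction and a left translation, we may assume that the first $k-1$ cosets are the subgroups $K_{H_i}$. Let $Y$ be the last coset.

Choose coordinates in which all the $H_i$ are coordinate hyperplanes. Let $\varphi_i$ be the coordinate projection onto $H_i$, so that $\varphi_i(H_k)\subseteq H_k$. For $i<k$, pick $a_i\in Y\cap K_{H_i}$. Then $Y=a_iK_{H_k}$ and $(\varphi_i)_*$ fixes $a_i$, so $(\varphi_i)_*(Y)\subseteq Y$.

Thus $(\varphi_1\cdots\varphi_{k-1})_*(Y)$ is a nonempty subset of $Y$. It also lies in $K_{H_1\cap\dots\cap H_{k-1}}$, and hence in each of the other cosets. ∎

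## 3. Fixed vectors are almost orthogonal

All representations below are finite-dimensional and unitary. The following estimate is the main technical step. Its constant does not depend on $d$ or on the nilpotency class of $K_W$.

**Proposition 7.** Let $W=W_1+W_2$ be a proper subspace of $V$. Let $\pi$ be a representation of $K_W$ with no nonzero invariant vector. If $f_k$ is fixed by $K_{W_k}$ for $k=1,2$, then
$$|\langle f_1,f_2\rangle|\le\frac2{\sqrt q}\,\|f_1\|\,\|f_2\| .$$

*Proof.* By orthogonal decomposition and Cauchy–Schwarz, we may assume that $\pi$ is irreducible and nontrivial. Let $\mathcal H$ be its space.

*Step 1: an element acting as a scalar.* By Lemma 4(b), there is a $W$-word $z$ with $\pi(1+z)\ne I$. Choose one of maximal length $\ell$, and let it start at $p$. Then $\ell\le2d-2$, and $\pi$ is trivial on $1+A_W^{\ge\ell+1}$ by Lemma 4(b). By (2), the commutator of $1+z$ with any element of $K_W$ lies in that subgroup. By Schur's lemma, $\pi(1+z)$ is a scalar, and this scalar is not $1$.

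*Step 2: an abelian subgroup.* For $0\le i<j\le\ell$, let $B_{ij}$ be the span of the $W$-words that start at $p+i$ and have length $j-i$. The residues $p,\dots,p+\ell$ are distinct modulo $2d$. So these spaces multiply like the blocks of an upper triangular matrix:
$$B_{ij}B_{jm}\subseteq B_{im},\qquad B_{ij}B_{j'm}=0\quad\text{for } j\ne j'.$$
Put
$$C=\bigoplus_{i<\ell}B_{i\ell},\qquad R=\bigoplus_{i<j<\ell}B_{ij},\qquad R_k=R\cap A_{W_k}\quad(k=1,2).$$
Then $z\in C$, $C^2=CR=0$ and $RC\subseteq C$. Thus $1+C$ is isomorphic to the additive group of $C$, and
$$(1+r)(1+c)(1+r)^{-1}=1+c+rc\qquad(r\in R,\ c\in C). \tag{4}$$
Each $R_k$ is a subalgebra, and $1+R_k\le K_{W_k}$ by Lemma 4(b).

Let $C^*$ be the $\mathbb F_q$-dual of $C$. There is an orthogonal decomposition $\mathcal H=\bigoplus_{\xi\in C^*}\mathcal H_\xi$, where $1+c$ acts on $\mathcal H_\xi$ as the scalar $\psi(\xi(c))$. By Step 1, $\mathcal H_0=0$. Let $F_k(\xi)$ be the norm of the $\mathcal H_\xi$-component of $f_k$. Then
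$$|\langle f_1,f_2\rangle|\le\sum_\xi F_1(\xi)F_2(\xi),\qquad\sum_\xi F_k(\xi)^2=\|f_k\|^2. \tag{5}$$

For $r\in R$, define $\xi r\in C^*$ by $(\xi r)(c)=\xi(rc)$. Then $\xi\mapsto\xi+\xi r$ defines a right action of $1+R$ on $C^*$. By (4), $\pi(1+r)^{-1}$ maps $\mathcal H_\xi$ onto $\mathcal H_{\xi+\xi r}$. Therefore $F_k$ is constant on each orbit of $1+R_k$. These orbits have the form $\xi+\xi R_k$, so they are affine subspaces of $C^*$.

*Step 3: two sets of small mass.* Define the *order* $o(\xi)$ to be the least length of a $W$-word $c\in C$ with $\xi(c)\ne0$, and set $o(0)=\infty$. For each integer $t$, the set $\{\xi:o(\xi)>t\}$ is a linear subspace of $C^*$.

Let $E_k$ be the set of all $\xi$ whose $(1+R_k)$-orbit contains an element of order smaller than $o(\xi)$. Note that $0\notin E_k$. Consider an orbit $\Omega\ne\{0\}$, and let $t$ be the least order occurring in it. Then
$$E_k\cap\Omega=\Omega\cap\{\xi:o(\xi)>t\}.$$
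This set is empty or a proper affine subspace of $\Omega$, so it has at most $|\Omega|/q$ elements. Since $F_k$ is constant on orbits, we obtain
$$\sum_{\xi\in E_k}F_k(\xi)^2\le\frac{\|f_k\|^2}{q}. \tag{6}$$

*Step 4: the two sets cover the common support.* Suppose that $F_1(\xi)F_2(\xi)\ne0$. Then $\xi\ne0$.

The vector $f_k$ is fixed by $1+[w]_{p+\ell-1}$ for every $w\in W_k$. Hence $\psi(\xi([w]_{p+\ell-1}))=1$ for all $w\in W_k$. As $W_k$ is an $\mathbb F_q$-subspace, $\xi([w]_{p+\ell-1})=0$ for all $w\in W_k$. This holds for both $k$, and therefore for all $w\in W$. So $t=o(\xi)$ satisfies $2\le t\le\ell$.

Choose a $W$-word in $C$ of length $t$ on which $\xi$ is nonzero. Write it as $rc$, where $r=[w]_{p+\ell-t}\in R$ and $c\in C$ is a $W$-word of length $t-1$. Since $W=W_1+W_2$, linearity in $w$ lets us assume that $w\in W_k$ for some $k$. Then $r\in R_k$, and
$$(\xi+\xi r)(c)=\xi(c)+\xi(rc)=\xi(rc)\ne0 .$$
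So $o(\xi+\xi r)<t$, which means that $\xi\in E_k$.

Finally, (5), (6) and Cauchy–Schwarz give
$$|\langle f_1,f_2\rangle|\le\sum_{\xi\in E_1}F_1(\xi)F_2(\xi)+\sum_{\xi\in E_2}F_1(\xi)F_2(\xi)\le\frac2{\sqrt q}\|f_1\|\|f_2\|.\qquad∎$$

We now pass from proper subspaces to $V$ itself.

**Proposition 8.** Let $q\ge17$, and let $H_1\ne H_2$ be hyperplanes of $V$. In a representation of $G$ with no nonzero invariant vector, let $f_k$ be fixed by $K_{H_k}$ for $k=1,2$. Then
$$|\langle f_1,f_2\rangle|\le\frac2{\sqrt q-2}\,\|f_1\|\,\|f_2\| .$$

*Proof.* Fix the representation and put $\delta=2/\sqrt q$. Let $\theta$ be the maximum of $|\langle f_1,f_2\rangle|$ over all pairs of distinct hyperplanes and all corresponding fixed vectors of norm at most $1$. We may assume $\theta>0$. Choose $H_1,H_2$ and unit vectors $f_1,f_2$ attaining it.

We have $\theta<1$. Otherwise $f_1$ would be fixed by both $K_{H_1}$ and $K_{H_2}$, and hence by $G$, by (3).

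Since $d\ge3$, there is a hyperplane $H$ such that $H_1,H_2,H$ are independent. Let $P$ be the orthogonal projection onto the $K_H$-fixed vectors, and put $\alpha_k=\|Pf_k\|$. By the definition of $\theta$, we have $\alpha_k\le\theta$.

The space $\ker P$ is a representation of $K_H$ with no nonzero invariant vector. It contains $f_k-Pf_k$, which is fixed by $K_{H\cap H_k}$. Also $(H\cap H_1)+(H\cap H_2)=H$. Proposition 7 therefore gives
$$\theta\le\alpha_1\alpha_2+\delta\sqrt{(1-\alpha_1^2)(1-\alpha_2^2)}\le\alpha_1\alpha_2+\delta(1-\alpha_1\alpha_2)\le\theta^2+\delta(1-\theta^2).$$
Subtracting $\theta^2$ and dividing by $1-\theta$ gives $\theta\le\delta(1+\theta)$. Hence $\theta\le\delta/(1-\delta)=2/(\sqrt q-2)$. ∎

## 4. From one complex to an infinite family

Let $T$ be a finite pure $n$-dimensional complex, $n\ge2$. A *realization* of $T$ in $V$ assigns a hyperplane $H_v$ to each vertex $v$, so that the hyperplanes assigned to the vertices of any face are independent. For a face $\tau$, put
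$$W_\tau=\bigcap_{v\in\tau}H_v,\qquad K_\tau=K_{W_\tau},$$
with $W_\emptyset=V$ and $K_\emptyset=G$. We write $K_v$ for $K_{\{v\}}$. An automorphism $\gamma$ of $T$ is *linear* if there is $\varphi\in\mathrm{GL}(V)$ with $\varphi(H_v)=H_{\gamma v}$ for all $v$.

Define a complex $X_s(T)$ as follows. Its vertices are the pairs $(v,gK_v)$, where $v$ is a vertex of $T$ and $g\in G$. Its faces are the sets
$$\sigma(\tau,g)=\{(v,gK_v):v\in\tau\},\qquad\tau\in T,\ g\in G .$$
We call $\tau$ the *type* of this face.

**Theorem 9.** Let $q\ge17$, and let $X=X_s(T)$ for some realization of $T$ in $V$.

(a) $X$ is pure $n$-dimensional and has no free faces. If $T$ is a clique complex, then so is $X$.

(b) $X$ has at least $2^{s/2}q^{-D(d)}$ vertices.

(c) The number of $n$-faces containing a vertex of type $v$ does not depend on $s$, and $\Delta(X)\le q^{D(d)}\Delta(T)$.

(d) Let $\sigma$ have type $\tau$, with $|\tau|\le n-1$. Counted with multiplicity, the spectrum of $M_\sigma$ consists of the spectrum of the link walk $M_\tau$ in $T$, together with eigenvalues of absolute value at most $2/(\sqrt q-2)$.

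(e) If the linear automorphisms of $T$ are transitive on its ordered $n$-faces, then $\operatorname{Aut}(X)$ is transitive on ordered $k$-faces for every $k\le n$.

*Proof.* The group $G$ acts on $X$ by left multiplication, transitively on the faces of each type. By Lemma 6(a), $K_\tau=\bigcap_{v\in\tau}K_v$. So the faces of type $\tau$ correspond bijectively to the cosets in $G/K_\tau$, and
$$\sigma(\tau,1)\subseteq\sigma(\rho,g)\iff\tau\subseteq\rho\ \text{ and }\ g\in K_\tau. \tag{7}$$
Hence, for $\tau\subseteq\rho$, each face of type $\tau$ lies in exactly $[K_\tau:K_\rho]$ faces of type $\rho$.

(a) Purity is inherited from $T$. If $\emptyset\neq\tau\subsetneq\rho$, then $W_\rho\subsetneq W_\tau\ne V$, so $[K_\tau:K_\rho]\ge q$ by Lemma 4(b). Thus there are no free faces.

Suppose that $T$ is a clique complex. The vertices of a clique in $X$ have distinct, pairwise adjacent types, and these form a face $\tau$ of $T$. The corresponding cosets intersect pairwise. By Lemma 6(b) they have a common element $g$, so the clique is the face $\sigma(\tau,g)$.

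(b) and (c) follow from the counts above, Lemma 4(c) and Lemma 5.

(d) We may assume that $\sigma=\sigma(\tau,1)$. By Lemma 4(c), $|K_\rho|$ is the same for all $n$-faces $\rho$ of $T$. So, by (7), a uniformly random $n$-face containing $\sigma$ can be sampled as $\sigma(\rho,g)$, where $\rho$ is a uniformly random $n$-face of $T$ containing $\tau$, and $g\in K_\tau$ is uniform and independent of $\rho$.

Let $f$ be a function on the vertices of the link of $\sigma$. For each vertex $v$ of the link of $\tau$, define $f_v(g)=f(v,gK_v)$ for $g\in K_\tau$. This identifies $f$ with a family of functions $f_v\in L^2(K_\tau)$, where $f_v$ is invariant under right translation by $K_{\tau\cup\{v\}}$. Give $K_\tau$ the uniform probability measure, and let $(u,v)$ be the random pair that defines $M_\tau$. Then
$$\langle f,f'\rangle=\mathbb E_v\langle f_v,f'_v\rangle,\qquad\langle f,M_\sigma f'\rangle=\mathbb E_{(u,v)}\langle f_u,f'_v\rangle .$$

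Let $L_0$ be the space of those $f$ for which every $f_v$ is constant. Its orthogonal complement $L_1$ consists of those $f$ for which every $f_v$ has mean zero. The formulas above show that both spaces are invariant under $M_\sigma$, and that $M_\sigma$ acts on $L_0$ as $M_\tau$.

The subspaces $W_{\tau\cup\{u\}}$ and $W_{\tau\cup\{v\}}$ are distinct hyperplanes of $W_\tau$, so their sum is $W_\tau$. The right regular representation of $K_\tau$ on functions of mean zero has no nonzero invariant vector. Apply Proposition 7 to it if $\tau\ne\emptyset$, and Proposition 8 if $\tau=\emptyset$. For $f\in L_1$ we get
$$|\langle f,M_\sigma f\rangle|\le\frac2{\sqrt q-2}\,\mathbb E_{(u,v)}\big[\|f_u\|\|f_v\|\big]\le\frac2{\sqrt q-2}\,\|f\|^2 .$$
Since $M_\sigma$ is self-adjoint, this proves (d).

(e) Let $\gamma$ be a linear automorphism of $T$, with associated map $\varphi\in\mathrm{GL}(V)$. Then $\varphi_*$ is an automorphism of $G$, and $\varphi_*(K_v)=K_{\gamma v}$. So
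$$(v,gK_v)\mapsto(\gamma v,\varphi_*(g)K_{\gamma v})$$
is an automorphism of $X$. These automorphisms are transitive on the ordered $n$-faces of the form $\sigma(\rho,1)$. Every $n$-face is a $G$-translate of a face of this form, which proves the claim for $k=n$. The other cases follow from purity. ∎

The construction is explicit. In (1), all factors except the first and the last are one-dimensional, so $\dim A=O(s)$ for fixed $d$. For fixed $T$, $q$ and $d$, the complex has $\Theta(|G|)$ vertices, and $s\le2\log_2|G|$. Listing $G$ by breadth-first search from its generators therefore builds $X_s(T)$ in time polynomial in its size.

## 5. Proofs of the main results

### Proof of Theorem 3

Take $d=n+1$. Let $T$ be a single $n$-simplex, realized by the coordinate hyperplanes. Then $X_s(T)$ is $(n+1)$-partite. The complex $T$ is a clique complex of degree $1$, and every permutation of its vertices is linear. Its link walks are simple random walks on complete graphs, so their nontrivial eigenvalues are negative. Since $2/(\sqrt q-2)<1$ and $D(n+1)\le4^{n+1}$, all the assertions follow from Theorem 9. ∎

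### A two-sided complex of types

Let $q$ be odd. We use two classical facts about a nondegenerate symmetric bilinear form on an $m$-dimensional space over $\mathbb F_q$. Call $x$ a *unit vector* if $x\cdot x=1$.

* The number of unit vectors is $q^{m-1}\pm q^{\lfloor(m-1)/2\rfloor}$ [LN, Theorems 6.26 and 6.27]. For $m\ge2$ it is therefore at least $q^{m-1}(1-1/q)$.
* By Witt's extension theorem, the orthogonal group is transitive on ordered orthonormal $k$-tuples, for each $k$.

Take $d=n+2$, choose a nonsquare $\nu\in\mathbb F_q$, and equip $V$ with the form
$$x\cdot y=x_1y_1+\dots+x_{d-1}y_{d-1}+\nu x_dy_d .$$
Let $T$ be the complex whose vertices are the unit vectors and whose faces are the orthonormal sets. Orthonormal sets are linearly independent, so $H_x=x^\perp$ is a realization of $T$.

**Lemma 10.** $T$ is a pure $n$-dimensional clique complex with $\Delta(T)\le q^{d^2}$. Its linear automorphisms are transitive on ordered $n$-faces. It is a two-sided $\frac{2\sqrt q}{q-1}$-expander.

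*Proof.* By definition $T$ is a clique complex. An orthonormal set of size at most $n$ has a nondegenerate orthogonal complement of dimension at least $2$, so it can be extended. There is no orthonormal set of size $n+2$, because the discriminant of the form is a nonsquare. Hence $T$ is pure of dimension $n$, and $\Delta(T)\le|V|^n\le q^{d^2}$. Orthogonal maps induce linear automorphisms of $T$, so transitivity follows from Witt's theorem.

Let $\tau$ be a face with $|\tau|\le n-1$. Put $U=\tau^\perp$ and $r=\dim U\ge3$, and let $S$ be the set of unit vectors in $U$. By Witt's theorem, the orthogonality graph on $S$ is regular and $M_\tau$ is the simple random walk on it. Its valency is the number of unit vectors in a nondegenerate space of dimension $r-1$, which is at least $q^{r-2}(1-1/q)$.

For $x,y\in S$ we have
$$\mathbf 1[x\cdot y=0]=\frac1q+\frac1{q(q-1)}\sum_{a,b\in\mathbb F_q^\times}\psi(ax\cdot by).$$
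Let $f:S\to\mathbb C$ have sum zero. Define $h:U\to\mathbb C$ by
$$h(z)=\sum_{(a,x)\in\mathbb F_q^\times\times S:\ ax=z}f(x).$$
Each such sum has at most two terms, because $a^2=z\cdot z$. So $\|h\|^2\le2(q-1)\|f\|^2$, where norms now refer to counting measure.

The matrix $(\psi(z\cdot z'))_{z,z'\in U}$ is $q^{r/2}$ times a unitary matrix. Therefore
$$\Big|\sum_{x\cdot y=0}f(x)\overline{f(y)}\Big|=\frac1{q(q-1)}\Big|\sum_{z,z'\in U}h(z)\overline{h(z')}\,\psi(z\cdot z')\Big|\le2q^{r/2-1}\|f\|^2 .$$
Dividing by the valency and using $r\ge3$, we find that every nontrivial eigenvalue of $M_\tau$ has absolute value at most
$$\frac{2q^{1-r/2}}{1-1/q}\le\frac{2\sqrt q}{q-1}.\qquad∎$$

### Proof of Theorem 1

Let $X_s=X_s(T)$, with $T$ as in Lemma 10. For $q\ge17$,
$$\frac{2\sqrt q}{q-1}\le\frac2{\sqrt q-2}<1 .$$
So Lemma 10 and Theorem 9(d) give item 4, and with it strong gallery connectivity. The rest of item 1, and items 2 and 5, follow from parts (a), (b) and (e) of Theorem 9.

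By item 5, all vertices lie in the same number $Q$ of $n$-faces. By Theorem 9(c), $Q$ does not depend on $s$. Since $d=n+2\ge4$,
$$\log_qQ\le2^{2d-1}+d\,2^d+d^2\le\Big(\frac12+\frac14+\frac14\Big)4^d=4^{n+2}.\qquad∎$$

### Proof of Corollary 2

By Bertrand's postulate there is a prime $q$ with $16/\lambda^2<q\le32/\lambda^2$. Then $q\ge17$ and $2/(\sqrt q-2)\le4/\sqrt q<\lambda$. Theorem 1 gives
$$\Delta_n(\lambda)\le(32/\lambda^2)^{4^{n+2}}\le(6/\lambda)^{2^{2n+5}} .$$

For the lower bound, consider a link walk on $m$ vertices in a two-sided $\lambda$-expander. Its trace is zero, so $0\ge1-(m-1)\lambda$, and hence $m>1/\lambda$. Starting from any vertex, we can therefore add $n-1$ further vertices in order, keeping a face at each step, in at least $\lambda^{-(n-1)}$ ways. Each such sequence lies in an $n$-face through the starting vertex, and each of these faces contains $n!$ such sequences. So the degree is at least $\lambda^{-(n-1)}/n!$. ∎

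## 6. Concluding remarks

Theorem 9 applies to every pure $n$-dimensional complex $T$ with at most $q$ vertices. Identify the vertices with distinct elements of $\mathbb F_q$, let $V$ be the space of polynomials of degree at most $n$, and let $H_v$ consist of the polynomials vanishing at $v$. This is a realization, by interpolation.

This gives a smaller exponent if one does not require the clique property or full symmetry. For $n=2$, take $q$ as in Corollary 2, and let $T$ be the complete two-dimensional complex on $\lceil1/\lambda\rceil+2$ vertices. This $T$ is a two-sided $\lambda$-expander of degree $O(\lambda^{-2})$. For $d=3$ and a hyperplane $H$, formula (1) gives $\dim A_H=2(6+2+9)=34$. Hence $\Delta_2(\lambda)=O(\lambda^{-70})$.

The best exponent in Corollary 2 remains open. In particular, I do not know whether it can be taken polynomial in $n$.
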